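\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cau}{\mathcal{C}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dist}{dist}

\title{Long-time Limits of Bounded Solutions of the One-dimensional Gross-Pitaevskii Equation and the Hydrodynamic Riemann Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

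\begin{abstract}
We show that every long-time limit of a bounded solution of the one-dimensional Gross-Pitaevskii equation is governed by one threshold in the Lax spectrum. Below the threshold, the limit inherits the spectral gaps that the initial data have at $-\infty$ and is reflectionless on their absolutely continuous spectrum. Above it, the same holds with $+\infty$. No condition at spatial infinity is imposed. This is a dynamical version of Remling's theorem. We deduce that the rarefaction waves, dispersive shock waves and vacuum zones predicted by Whitham theory describe the Riemann problem for all end states, all data of finite relative energy, and all rays. We also determine the long-time spectrum in the collision of two arbitrary smooth periodic waves.
\end{abstract}

\section{Introduction}

This paper concerns the long-time behavior of solutions $q:\R\times\R\to\C$ of the Gross-Pitaevskii equation
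\begin{equation}\tag{GP}
i\del_tq+\del_{xx}q-2(|q|^2-1)q=0\,.
\end{equation}
Where $q\neq0$, the density $\rho=|q|^2$ and the velocity $v=\Imag(\del_xq/q)$ obey the equations of a quantum fluid,
\begin{equation}\tag{hGP}
\del_t\rho+2\del_x(\rho v)=0\,,\qquad
\del_tv+\del_x(v^2)+2\del_x\rho=\del_x\Big(\frac{\del_{xx}\sqrt\rho}{\sqrt\rho}\Big)\,.
\end{equation}
R. Wegner \cite{Wegner} proved that (hGP) is globally well-posed near the rest state $(\rho,v)=(1,0)$, below the energy $\frac43$ that is needed to create a vacuum.

The basic large-scale question about a fluid is the Riemann problem: what happens when two different states $(\rho_-,v_-)$ and $(\rho_+,v_+)$ are put in contact? Such data have infinite energy, and vacuum can form. Without its right-hand side, (hGP) is the shallow water system, which answers with rarefaction waves and shocks. For the quantum fluid each shock is expected to turn into an expanding train of cnoidal waves. We prove this for all data of finite relative energy, as a consequence of a theorem on all bounded solutions of (GP).

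\subsection{Related results for the Gross-Pitaevskii equation}

The Lax pair of (GP) is due to V.E. Zakharov and A.B. Shabat \cite{ZS}. H. Koch and X. Liao \cite{KL} used it to construct conserved energies under the condition $|q|\to1$. Under the same condition, dark solitons are asymptotically stable in the energy space \cite{BGS}, and precise asymptotics are known for data in weighted spaces \cite{CJ,WF}. For localized perturbations of a finite-gap solution see \cite{FLYZ} and its references. Global solutions with no condition at infinity were recently constructed in \cite{KWXZ,Klaus}.

The model for our main result is a theorem of C. Remling \cite{Remling}, which builds on work of S.V. Breimesser and D.B. Pearson \cite{BP}: every limit of spatial translates of a half-line Jacobi matrix is reflectionless on the absolutely continuous spectrum. For limits along the Toda and KdV flows, Remling \cite{Remling2} proved the weaker statement that the modulus of the reflection coefficient cannot increase. We obtain the full conclusion along the flow of (GP).

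\subsection{Related results for the hydrodynamic Riemann problem}

A.V. Gurevich and L.P. Pitaevskii \cite{GP} described the dispersive shock wave of the KdV equation by Whitham's formal averaging method. For (hGP) this was done in \cite{GK}, and the six possible wave patterns were classified in \cite{EGGK}. R.F. Bikbaev \cite{Bikbaev} described such transitions by finite-gap solutions with a moving branch point. A single spectral threshold also appears in the formal solution of Riemann problems in generalized hydrodynamics \cite{BCDF,CDY}. See \cite{EH} for a survey.

The rigorous results for (GP) rest on steepest descent for Riemann-Hilbert problems. R. Jenkins \cite{Jenkins} treated a family of exact steps, and D.-S. Wang and P. Yan \cite{WY} treated exact steps in the six cases. S. Fromm, J. Lenells and R. Quirchmayr \cite{FLQ} studied data that converge rapidly to a plane wave on one side and to zero on the other. That method yields phases and rates of convergence, but it needs regular scattering data. For the data considered here the usual Jost solutions need not exist, and there may be infinitely many eigenvalues.

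\subsection{Functional analytic framework}

\begin{definition}[Solutions and escaping sequences]\label{def:sol}
A solution of (GP) on an open interval $I\ni0$ is a distributional solution $q\in C(I;H^1_\loc(\R))$ that is bounded on $I'\times\R$ for each compact $I'\subset I$. We write $q_0=q(0)$. A sequence $(t_n,x_n)$ escapes with velocity $c\in[-\infty,\infty]$ if $t_n>0$, $t_n+|x_n|\to\infty$ and $x_n/t_n\to c$.
\end{definition}

Let $\sigma_1,\sigma_3$ be the Pauli matrices. For $q\in L^\infty(\R)$ the Lax operator
\[
L_q=i\sigma_3(\del_x-Q)\,,\qquad Q=\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix},
\]
is self-adjoint in $L^2(\R;\C^2)$. For $z$ in the upper half-plane $\C^+$, the equation $L_q\psi=z\psi$ has solutions $\psi^\pm\neq 0$ in $L^2(\R_\pm)$, unique up to a factor. The Weyl functions
\[
s_+(x;z)=\psi^+_1/\psi^+_2\,,\qquad s_-(x;z)=\psi^-_2/\psi^-_1
\]
map $\C^+$ holomorphically into the unit disc, so they have boundary values at almost every $\lambda\in\R$. We write $s_\pm(z)=s_\pm(0;z)$.

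Let $\Sigma^\pm_\ess$ be the essential spectrum of $L_q$ on $\R_\pm$, with any self-adjoint boundary condition. Its complement is the largest open subset of $\R$ across which $s_\pm$ extends holomorphically with $|s_\pm|=1$. The essential support of the absolutely continuous spectrum on $\R_\pm$ and the modulus of the reflection coefficient are
\begin{equation}\label{eq:r}
\Sigma^\pm_\ac=\{\lambda\in\R:|s_\pm(\lambda)|<1\}\,,\qquad
r_q=\frac{|s_+-\overline{s_-}|}{|1-s_+s_-|}\in[0,1]\,.
\end{equation}
We call $q$ \emph{reflectionless} on a set if $r_q=0$ almost everywhere on it. Plane waves, dark solitons and periodic potentials are reflectionless on their spectra.

Given $q_0$ and $\lambda\in[-\infty,\infty]$, we glue the left and right spectra of $q_0$ at $\lambda$:
\[
\Sigma_\bullet(\lambda)=\big(\Sigma^-_\bullet\cap(-\infty,\lambda)\big)\cup\big(\Sigma^+_\bullet\cap(\lambda,\infty)\big)\,,\qquad\bullet\in\{\ess,\ac\}\,.
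\]

\subsection{Main results}

\begin{theorem}[Long-time limits of bounded solutions]\label{thm:main}
Let $q$ be a global solution of (GP) with $|q|\le M$. Let $(t_n,x_n)$ escape with velocity $c$, and suppose that $q(t_n,x_n+\cdot)\to q_\infty$ weak-$*$ in $L^\infty(\R)$. Then there is $\lambda_*\in[-\infty,\infty]$ such that:
\begin{enumerate}[(i)]
\item $\sigma(L_{q_\infty})\subset\sigma(L_{q_0})\cap\big(\Sigma_\ess(\lambda_*)\cup\{\lambda_*\}\big)$.
\item $q_\infty$ is reflectionless on $\Sigma_\ac(\lambda_*)$.
\end{enumerate}
Moreover $|c+4\lambda_*|\le C(M)$ if $c\in\R$, and $\lambda_*=\mp\infty$ if $c=\pm\infty$.
\end{theorem}

In the two applications below, boundedness is part of the conclusion. For the Riemann problem, let $\rho_\pm\ge0$ and $v_\pm\in\R$. We say that $q_0\in H^1_\loc(\R)$ has \emph{finite relative energy} if, for both signs,
\begin{equation}\tag{R}
\int_{\R_\pm}|\del_xq_0-iv_\pm q_0|^2+\big(|q_0|-\sqrt{\rho_\pm}\big)^2\dd x<\infty\,.
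\end{equation}
In fluid variables the first term is $(\del_x\sqrt\rho)^2+\rho(v-v_\pm)^2$. The Riemann invariants of the end states are
\[
a_\pm=-\tfrac12v_\pm-\sqrt{\rho_\pm}\,,\qquad b_\pm=-\tfrac12v_\pm+\sqrt{\rho_\pm}\,.
\]
For $\lambda\in\R$ set
\begin{equation}\label{eq:lambdas}
\begin{aligned}
\lambda_1&=\min(a_-,\lambda)\,,&\lambda_2&=\min(b_-,\lambda)\,,\\
\lambda_3&=\max(a_+,\lambda)\,,&\lambda_4&=\max(b_+,\lambda)\,.
\end{aligned}
\end{equation}
Let $S$ be the complement of $(\lambda_1,\lambda_2)\cup(\lambda_3,\lambda_4)$, with its isolated point removed if it has one. Let $R_S$ be the monic polynomial with simple zeros at the endpoints of $S$. The quasi-momentum $k$ and the quasi-energy $\omega$ of $S$ are the holomorphic functions on $\C^+$ that are real on $S$, whose derivatives are real polynomials divided by $\sqrt{R_S}$, and for which $k'=1+O(z^{-2})$ and $\omega'=4z+O(z^{-2})$. Define
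\begin{equation}\label{eq:V}
V(\lambda)=-\lim_{z\to\lambda}\frac{\Imag\omega(z)}{\Imag k(z)}\,.
\end{equation}
This is the soliton velocity if $\lambda$ lies in a gap of $S$, the group velocity $-\mathrm d\omega/\mathrm dk$ if $\lambda$ lies inside $S$, and Whitham's characteristic velocity if $\lambda$ is an endpoint.

\begin{theorem}[The Riemann problem]\label{thm:riemann}
Let $q_0$ satisfy (R). Then (GP) has a global solution with data $q_0$, and every such solution $q$ is bounded and uniformly equicontinuous in $x$. The function $V$ is a decreasing homeomorphism of $\R$.

Let $(t_n,x_n)$ escape with velocity $c$, and let $q_\infty$ be a locally uniform limit point of $q(t_n,x_n+\cdot)$. If $c=\pm\infty$, then $q_\infty$ is a plane wave with state $(\rho_\pm,v_\pm)$. If $c\in\R$, take $\lambda=V^{-1}(c)$ in \eqref{eq:lambdas} and put
\begin{gather*}
g_1=\frac{\lambda_2-\lambda_1}2\,,\qquad g_2=\frac{\lambda_4-\lambda_3}2\,,\qquad d=\frac{\lambda_3+\lambda_4-\lambda_1-\lambda_2}2\,,\\
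\rho_1=(g_1-g_2)^2\,,\qquad\rho_2=(g_1+g_2)^2\,,\qquad\rho_3=d^2\,.
\end{gather*}
Then $q_\infty$ is smooth, and for some $x_0$
\begin{equation}\label{eq:cnoidal}
\begin{aligned}
|q_\infty|^2&=\rho_1+(\rho_2-\rho_1)\sn^2\Big(\sqrt{\rho_3-\rho_1}\,(x-x_0)\,\Big|\,\frac{\rho_2-\rho_1}{\rho_3-\rho_1}\Big)\,,\\
\Imag(\overline{q_\infty}\,\del_xq_\infty)&=d(g_1^2-g_2^2)-\tfrac12(\lambda_1+\lambda_2+\lambda_3+\lambda_4)|q_\infty|^2\,.
\end{aligned}
\end{equation}
If $\rho_1=\rho_2$, the first line means $|q_\infty|^2=\rho_2$. If $\rho_1<\rho_2=\rho_3$, then $\sn=\tanh$, and $x_0=\infty$ is allowed. When $\lambda\in(a_-,b_-)\cap(a_+,b_+)$ is not an eigenvalue of $L_{q_0}$, only $x_0=\infty$ occurs.
\end{theorem}

\begin{remark}
These are the patterns predicted in \cite{EGGK}. As $c$ increases, $\lambda$ decreases and passes through the following kinds of zones.
\begin{enumerate}[(a)]
\item If $S=\R$, the limit is the vacuum $q_\infty=0$, and $c=-4\lambda$. For $\rho_\pm>0$ this happens exactly when $2v_-+4\sqrt{\rho_-}\le c\le2v_+-4\sqrt{\rho_+}$.
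\item If $S$ has one gap $(m-g,m+g)$, the state is $(\rho,v)=(g^2,-2m)$. For $|\lambda-m|>g$ it is an end state, and $c=-4\lambda+2g^2/(\lambda-m)$. For $\lambda=m\pm g$ we have $c=2v\mp2\sqrt\rho$, which is a rarefaction wave. For $|\lambda-m|<g$ we have $c=-2(\lambda+m)$. This is the middle state, which carries dark solitons on at most countably many rays.
\item If $S$ has two gaps, the limit is a cnoidal wave. It is unmodulated for $b_-<\lambda<a_+$. Otherwise $\lambda$ is an endpoint of $S$, and the zone is a dispersive shock wave.
\end{enumerate}
For example, let $v_\pm=0$, $\rho_+=1$ and $\rho_-=A^2$ with $A>1$. The rarefaction wave fills $-2A<c<A-3$, and the dispersive shock fills $A+1<c<4A-2/A$.
\end{remark}

\begin{theorem}[Collision of two periodic waves]\label{thm:periodic}
Let $q_\pm$ be smooth periodic functions with arbitrary periods, and let $q_0\in H^1_\loc(\R)$ satisfy
\begin{equation}\tag{P}
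q_0-q_\pm\in W^{2,1}(\R_\pm)\,.
\end{equation}
Then (GP) has a global solution with data $q_0$, and every such solution $q$ is bounded and uniformly equicontinuous in $x$. There is a decreasing homeomorphism $\Lambda$ of $[-\infty,\infty]$, which depends only on the sets $\sigma(L_{q_\pm})$, with the following property. If $(t_n,x_n)$ escapes with velocity $c$, then every locally uniform limit point of $q(t_n,x_n+\cdot)$ is reflectionless on
\[
\big(\sigma(L_{q_-})\cap(-\infty,\Lambda(c))\big)\cup\big(\sigma(L_{q_+})\cap(\Lambda(c),\infty)\big)\,,
\]
and its spectrum equals this set, up to the single point $\Lambda(c)$.
\end{theorem}

\begin{remark}
Generic periodic potentials have infinitely many gaps. To our knowledge Theorem \ref{thm:periodic} is then new even for $q_-=q_+$. All three theorems hold along every sequence of times and on every ray, including the borders between zones. They give no rate of convergence, and they do not determine phases such as $x_0$.
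\end{remark}

\begin{remark}
The proof of Theorem \ref{thm:main} studies the exponential rate $u(z)$ at which $\psi^+$ decays along $(t_n,x_n)$. This rate is harmonic in $\C^+$. Its positive and negative parts extend subharmonically across $\R$, and this leaves room for only one sign change $\lambda_*$ on $\R$. Where $u>0$, a two-point Green's function is asymptotically the Cauchy transform of a weakly null sequence of measures. Plancherel's theorem then bounds the limiting spectral density from below, and only reflectionless potentials satisfy the bound. The idea of comparing the two Green's functions with their Cauchy transforms comes from the proof of de Branges' ordering theorem \cite{deBranges}.
\end{remark}

\textbf{Organization of the paper.} Section 2 contains the proof of Theorem \ref{thm:main}. Theorems \ref{thm:riemann} and \ref{thm:periodic} are deduced in Section 3. The appendices treat the spectral properties of the initial data and two existence statements.

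\section{Long-time limits of bounded solutions}

\subsection{Notations and preliminaries}

Throughout, $y=\Imag z$. For a matrix $A$ we write $A^\dagger$ for the adjoint and $\Real A=\frac12(A+A^\dagger)$. A locally integrable function is called subharmonic if its distributional Laplacian is nonnegative. Isolated points are removable for bounded subharmonic functions. We use standard Weyl and Floquet theory \cite{CG,Weidmann} and standard facts on boundary values \cite{Koosis}.

The Cauchy transform of a finite measure $\nu$ on $\R$ is
\[
\Cau\nu(z)=\frac1{\pi i}\int\frac{\dd\nu(\lambda)}{\lambda-z}\,.
\]
Its boundary values from $\C^+$ satisfy Kolmogorov's and Plancherel's inequalities
\begin{equation}\label{eq:cauchy}
|\{|\Cau\nu|>\epsilon\}|\le C\epsilon^{-1}|\nu|(\R)\,,\qquad\|\Cau(h\dd\lambda)\|_{L^2}\le2\|h\|_{L^2}\,.
\end{equation}
A function $G$, holomorphic off $\R$, has \emph{jump} $\nu$ on an interval if $G-\Cau(\nu|_K)$ extends holomorphically across the interior of each compact subinterval $K$. The jump is unique. If $A,B$ are holomorphic near the interval, then $AGB$ has jump $A\nu B$.

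Let $H$ be holomorphic near a rectangle $[\alpha,\beta]+i[-\delta,\delta]$. The maximum principle gives
\begin{equation}\label{eq:max}
\|H\|\le\frac N{|y|}\text{ on the boundary}\quad\Longrightarrow\quad\|(z-\alpha)(z-\beta)H\|\le CN\text{ inside,}
\end{equation}
where $C$ depends only on the rectangle.

\subsubsection{The Weyl matrix}

Let $q\in L^\infty(\R)$ with $|q|\le M$. The equation $L_q\psi=z\psi$ reads $\del_x\psi=U\psi$ with $U=-iz\sigma_3+Q$. It implies
\begin{gather}
\del_x(|\psi_1|^2-|\psi_2|^2)=2y|\psi|^2\,,\label{eq:form}\\
\del_xs_+=q-2izs_+-\bar qs_+^2\,,\qquad\del_xs_-=\bar q+2izs_--qs_-^2\,.\label{eq:riccati}
\end{gather}
Integration of \eqref{eq:riccati} gives
\begin{equation}\label{eq:duhamel}
\begin{aligned}
s_+(x)&=-\int_0^\infty e^{2izh}(q-\bar qs_+^2)(x+h)\dd h\,,\\
s_-(x)&=\int_0^\infty e^{2izh}(\bar q-qs_-^2)(x-h)\dd h\,.
\end{aligned}
\end{equation}
Hence $|s_\pm|\le\min(1,M/y)$. By the Schwarz-Pick lemma, $1-|s_\pm|$ is bounded below on compact subsets of $\C^+$, in terms of $M$ only.

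For $z\in\C^+$ let $Z=\left(\begin{smallmatrix}0&s_+\\s_-&0\end{smallmatrix}\right)$, and define the Weyl matrix by
\[
F=(1+Z)(1-Z)^{-1}=\frac1{1-s_+s_-}\begin{pmatrix}1+s_+s_-&2s_+\\2s_-&1+s_+s_-\end{pmatrix}.
\]
We extend it by $F(\bar z)=-F(z)^\dagger=-\sigma_1\overline{F(z)}\sigma_1$. On $\C^+$ we have $\det F=1$ and
\begin{equation}\label{eq:rankone}
F-\sigma_3=\frac2{1-s_+s_-}\binom{s_+}1(s_-,1)\,,\qquad F+\sigma_3=\frac2{1-s_+s_-}\binom1{s_-}(1,s_+)\,.
\end{equation}
Also $\Real F=(1-Z^\dagger)^{-1}(1-Z^\dagger Z)(1-Z)^{-1}>0$. So the jump of $F$ is a nonnegative matrix measure $\Omega$. This is the spectral measure of $L_q$, and its support is $\sigma(L_q)$. Its Lebesgue density is $\Real F(\lambda)$, and
\begin{equation}\label{eq:det}
\det\Real F(\lambda)=\frac{(1-|s_+|^2)(1-|s_-|^2)}{|1-s_+s_-|^2}=1-r_q(\lambda)^2\,.
\end{equation}
Since $\|F(i)\|\le C(M)$, we have $\|\Omega(K)\|\le C(M,K)$ for bounded $K$, and $\|F(z)\|\le C/|y|$ on bounded sets.

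\begin{lemma}\label{lem:weak}
If $q_n\to q$ weak-$*$ in $L^\infty(\R)$, then the Weyl functions converge locally uniformly in $\C^+$, their boundary values converge weak-$*$, and the spectral measures converge vaguely.
\end{lemma}
\begin{proof}
Normalize the solutions $\psi^+$ for $q_n$ by $\psi^+_2(0)=1$. They are locally equi-Lipschitz in $x$, and $2y\int_0^\infty|\psi^+|^2\le1$ by \eqref{eq:form}. Any limit point solves the equation for $q$ and obeys the same bound. Hence $s_+$ converges pointwise in $\C^+$, and so does $s_-$. The rest follows from Montel's theorem and the Poisson and Herglotz representations.
\end{proof}

\subsubsection{The transfer matrix}

Now let $q$ be a solution of (GP). We write $p=(t,x)$. The quantities $s_\pm(p;z)$, $F_p$, $\Omega_p$ belong to the potential $q(t,x+\cdot)$, and the index $0$ refers to $p=(0,0)$. The second matrix of the Lax pair is
\[
W=2zU+i\sigma_3\big(\del_xQ-(|q|^2-1)\big)\,.
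\]

\begin{lemma}\label{lem:T}
There is a matrix $T(p;z)$, entire in $z$, continuous and locally $H^1$ in $p$, such that $T(0;z)=1$, $\del_xT=UT$, $\del_tT=WT$ and
\begin{equation}\label{eq:sym}
\det T=1\,,\qquad T(z)\sigma_3T(\bar z)^\dagger=\sigma_3\,,\qquad T(\bar z)=\sigma_1\overline{T(z)}\sigma_1\,.
\end{equation}
On a time interval on which $|q|\le M$, we have
\begin{equation}\label{eq:growth}
\|T(p;z)T(p';z)^{-1}\|\le Ce^{C|p-p'|}\,,
\end{equation}
where $C$ depends only on $M$ and on a bound for $|z|$.
\end{lemma}
\begin{proof}
See Appendix B.
\end{proof}

From now on we normalize
\[
\psi^+(p;z)=T(p;z)\binom{s_+(0;z)}1\,,\qquad\psi^-(p;z)=T(p;z)\binom1{s_-(0;z)}\,.
\]
By \eqref{eq:growth} with $p'=(0,x)$, these functions lie in $L^2(\R_\pm)$ at every time. So they are the Weyl solutions of $L_{q(t)}$. By \eqref{eq:rankone}, $F_p\sigma_3\psi^\pm=\mp\psi^\pm$. Thus $F_p\sigma_3=TF_0\sigma_3T^{-1}$, and
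\begin{equation}\label{eq:transform}
F_p(z)=T(p;z)F_0(z)T(p;\bar z)^\dagger\,,\qquad\mathrm d\Omega_p=T\dd\Omega_0\,T^\dagger\,.
\end{equation}
On the real line $r=|\det(\psi^+,\sigma_1\overline{\psi^-})|/|\det(\psi^+,\psi^-)|$. By \eqref{eq:sym} it follows that
\begin{equation}\label{eq:rcons}
r_{q(t,x+\cdot)}=r_{q_0}\,.
\end{equation}

\begin{lemma}\label{lem:phase}
If $|q|\le M$, then for $z\in\C^+$
\[
\Big|\log|\psi_2^+(t,x;z)|+\Imag(zx+2z^2t)\Big|\le C(M)\,\frac{1+|t|+|x+4zt|}{1+y}\,.
\]
\end{lemma}
\begin{proof}
Let $\ell(t,x)$ be the expression between the outer bars, and let $\beta=\bar qs_+$. Then $\ell(0,0)=0$ and $|\beta|\le C/(1+y)$. We have
\[
\del_x\log\psi_2^+=iz+\beta\,,\qquad\del_t\log\psi^+_2=2iz^2+2z\beta-is_+\del_x\bar q+i(|q|^2-1)\,.
\]
By \eqref{eq:riccati}, $s_+\del_x\bar q=\del_x\beta-|q|^2+2iz\beta+\beta^2$. Therefore
\[
\del_x\ell=\Real\beta\,,\qquad\del_t\ell=\Real(4z\beta-i\beta^2-i\del_x\beta)\,.
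\]
Convolve $\ell$ in $x$ with a fixed test function $\varphi$ of integral one. This changes $\ell$ by $O(1/(1+y))$. The derivative of $\theta\mapsto(\ell*\varphi)(\theta t,\theta x)$ is the real part of $((x+4zt)\beta-it\beta^2)*\varphi-it\beta*\varphi'$. Integration over $0\le\theta\le1$ proves the claim.
\end{proof}

\subsection{The threshold}\label{sec:threshold}

Assume the hypotheses of Theorem \ref{thm:main}. Let $p_n=(t_n,x_n)$ and $T_n=T(p_n;\cdot)$. Put $\tau_n=t_n$ if $c\in\R$, and $\tau_n=|x_n|$ otherwise. By Lemma \ref{lem:phase}, the harmonic functions
\[
u_n(z)=-\tau_n^{-1}\log|\psi_2^+(p_n;z)|
\]
are uniformly bounded on bounded subsets of $\C^+$. We pass to a subsequence that converges locally uniformly in $\C^+$ to a harmonic function $u$. We extend $u$ by $u(\bar z)=u(z)$ and call it an \emph{exponent with velocity $c$}. There is $C_0=C_0(M)\ge1$ such that
\begin{equation}\label{eq:asym}
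\big|u-4\xi|y|\big|\le C_0\Big(1+\frac{|\xi|}{1+|y|}\Big)\,,\qquad\xi=\Real z+\frac c4\,,
\end{equation}
if $c\in\R$, and $\big|u\mp|y|\big|\le C_0$ if $c=\pm\infty$.

The Wronskian $\psi_1^-\psi_2^+(1-s_+s_-)$ does not depend on $p$. Hence $\tau_n^{-1}\log|\psi_1^-(p_n)|\to u$ in $\C^+$. By \eqref{eq:rankone} and the symmetries, the two-point Green's functions
\[
G_n^\pm=T_n(F_0\mp\sigma_3)
\]
satisfy
\begin{equation}\label{eq:Grate}
\tau_n^{-1}\log\|G_n^\pm\|\longrightarrow\mp u\qquad\text{locally uniformly in }\C\setminus\R\,.
\end{equation}
Both have the jump $T_n\dd\Omega_0$. Although $T_n$ may be exponentially large, this jump is uniformly bounded on bounded sets. Indeed, for $e,f\in\C^2$ the Cauchy-Schwarz inequality and \eqref{eq:transform} give
\begin{equation}\label{eq:CS}
e^\dagger T_n\dd\Omega_0\,f=h_n\,f^\dagger\mathrm d\Omega_0\,f\qquad\text{with}\qquad|h_n|^2f^\dagger\mathrm d\Omega_0\,f\le e^\dagger\mathrm d\Omega_{p_n}e\,.
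\end{equation}

\begin{lemma}\label{lem:sub}
The functions $u^+=\max(u,0)$ and $u^-=\max(-u,0)$ are subharmonic in $\C$. If $u^\mp=0$ near a compact set $B$, then $\|G_n^\pm\|\le e^{o(\tau_n)}/|y|$ uniformly on $B\setminus\R$.
\end{lemma}
\begin{proof}
Fix a large $N$. The function
\[
A_n^\pm=G_n^\pm-\Cau\big(T_n\dd\Omega_0|_{[-N,N]}\big)
\]
is holomorphic for $|\Real z|<N$. By \eqref{eq:CS}, the Cauchy transform is $O(1/|y|)$, uniformly in $n$. By \eqref{eq:growth} and \eqref{eq:max}, $\|A_n^\pm\|\le Ce^{C\tau_n}$ locally uniformly. So the subharmonic functions $\tau_n^{-1}\log^+\|A_n^\pm\|$ are locally uniformly bounded. By \eqref{eq:Grate} they converge to $u^\mp$ off $\R$, hence in $L^1_\loc$. This proves the first claim. If $u^\mp=0$ near $B$, the sub-mean value inequality shows that they tend to zero uniformly on $B$. This proves the second.
\end{proof}

Let $\mathcal O_\pm=\{z\in\C^+:\pm u(z)>0\}$ and $K_\pm=\overline{\mathcal O_\pm}\cap\R$.

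\begin{lemma}\label{lem:sign}
If $c=\pm\infty$, then $\mathcal O_\pm=\C^+$, and we set $\lambda_*=\mp\infty$. If $c\in\R$, there is $\lambda_*$ with $|c+4\lambda_*|\le C(M)$ such that $K_-=(-\infty,\lambda_*]$ and $K_+=[\lambda_*,\infty)$.
\end{lemma}
\begin{proof}
\textbf{No component of $\mathcal O_\pm$ lies in a horizontal strip.} Let $\mathcal O$ be a component of $\mathcal O_+$ inside $\{y<Y\}$. The case of $\mathcal O_-$ is the same. Being nonnegative, locally bounded and subharmonic, $u^+$ lies in $H^1_\loc(\C)$. The function $w=u\mathbf 1_{\mathcal O}$ is locally Lipschitz in $\C^+$, with $\nabla w=\mathbf 1_{\mathcal O}\nabla u^+$. So its even extension lies in $H^1_\loc(\C)$.

We test $\Delta u^+\ge0$ with $w\varphi^2$, where $\varphi=\varphi(\Real z)$ is Lipschitz with compact support. Together with Poincar\'e's inequality in $y$, this gives
\[
\int\varphi^2w^2\le Y^2\int\varphi^2|\nabla w|^2\le4Y^2\int(\varphi')^2w^2\,.
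\]
Since $w$ grows at most polynomially, the inequality extends to $\varphi=e^{-|\Real z|/(4Y)}$. It then forces $w=0$, a contradiction.

If $c=\pm\infty$, the set $\mathcal O_\mp$ lies in a strip and is therefore empty. The minimum principle finishes this case. From now on $c\in\R$.

\textbf{The sets $\mathcal O_\pm$ are connected.} Let $Y$ be large and $y\ge Y$. By \eqref{eq:asym}, $u$ has the sign of $\xi$ for $|\xi|\ge1$. By interior gradient estimates, $\del_\xi u=4y+O(1)>0$ for $|\xi|\le1$. So $\mathcal O_\pm\cap\{y\ge Y\}$ is connected, and the first step excludes further components.

\textbf{The sets $K_\pm$ are ordered.} By Lemma \ref{lem:sub}, $\Delta u$ is a signed Radon measure, and it is carried by $\R$. Locally, $\del_zu$ is therefore a Cauchy transform plus a holomorphic function. So it has nontangential limits almost everywhere. These are almost everywhere nonzero by Privalov's uniqueness theorem. At such a point $\lambda$, the function $u$ is strictly monotone along some short segment leaving $\lambda$ into $\C^+$. A shorter segment then lies in $\mathcal O_+$ or in $\mathcal O_-$, apart from its endpoint $\lambda$.

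Suppose that it lies in $\mathcal O_+$. By connectedness there is a simple polygonal arc in $\mathcal O_+$ from $\lambda$ to $\infty$ that ends with a vertical half-line. It cuts $\C^+$ into a part adjacent to $(-\infty,\lambda)$ and a part adjacent to $(\lambda,\infty)$. The connected set $\mathcal O_-$ contains the far left of the line $y=Y$, so it lies in the first part. Hence $K_-\subset(-\infty,\lambda]$. In the other case we get $K_+\subset[\lambda,\infty)$.

One of these alternatives holds for almost every $\lambda$, so $\sup K_-\le\inf K_+$. Also $K_-\cup K_+=\R$, because $u$ vanishes on no open set. This defines $\lambda_*\in[-\infty,\infty]$.

\textbf{The threshold is finite.} Let $D=3C_0$ and $\xi_0\ge4D$. On the rectangle $|\xi-\xi_0|\le2D$, $|y|\le D$, we have $u\ge2\xi_0(|y|-C_0)$ by \eqref{eq:asym}. Consider the harmonic function
\[
h=\frac{\xi_0}D\big(y^2-(\xi-\xi_0)^2\big)\,.
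\]
Near the boundary of the rectangle, $h<u$. The function $(h-u)^+$ is subharmonic off $\R$. Near a real point with $\xi\ne\xi_0$ we have $h<0$, so it equals the subharmonic function $(h+u^-)^+$. The remaining point is removable. The maximum principle gives $u\ge h$, and so $u>0$ for $\xi=\xi_0$ and $0<y<D$. As $\xi_0\ge4D$ was arbitrary, $\lambda_*+c/4\le4D$. The lower bound is symmetric.
\end{proof}

By the minimum principle, every real $\lambda>\lambda_*$ has a neighborhood in which $u>0$ off $\R$. Every real $\lambda<\lambda_*$ has one in which $u<0$ off $\R$. We prove both parts of Theorem \ref{thm:main} on $(\lambda_*,\infty)$. On $(-\infty,\lambda_*)$ one exchanges the signs $\pm$ and the two components of all vectors, and replaces $u$ by $-u$.

We write $F_\infty,\Omega_\infty$ for the Weyl matrix and the spectral measure of $q_\infty$. By Lemma \ref{lem:weak}, $\Omega_{p_n}\to\Omega_\infty$ vaguely.

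\subsection{Proof of Theorem \ref{thm:main} (i)}\label{sec:gaps}

The inclusion $\sigma(L_{q_\infty})\subset\sigma(L_{q_0})$ follows from \eqref{eq:transform}. Let $\lambda_0>\lambda_*$ and $\lambda_0\notin\Sigma_\ess^+$. Choose a small disc $B$ around $\lambda_0$ such that $u>0$ on $B\setminus\R$ and $s_+$ extends holomorphically to $B$ with $\frac12<|s_+|<2$. The extension satisfies $s_+(\bar z)=1/\overline{s_+(z)}$. Thus $\psi^+(p;\cdot)$ is holomorphic in $B$, and $|\psi^+(p;\bar z)|=|\psi^+(p;z)|/|s_+(z)|$.

The subharmonic functions $\tau_n^{-1}\log|\psi^+(p_n;\cdot)|$ are uniformly bounded on $B$ by \eqref{eq:growth}, and they converge to $-u$ off $\R$. So $-u$ is subharmonic in $B$. Since $u=u^+$ there, we obtain for later use that
\begin{equation}\label{eq:gapharm}
u\text{ is harmonic near }(\lambda_*,\infty)\setminus\Sigma^+_\ess\,.
\end{equation}
Since $-u<0$ almost everywhere in $B$, the sub-mean value inequality also shows that $\psi^+(p_n;\cdot)\to0$ uniformly near $\lambda_0$.

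By \eqref{eq:rankone} and symmetry, the row $(1,-s_+)$ annihilates $F_0-\sigma_3$ on both halves of $B$. Hence it annihilates the jump $\Omega_0$. This means that $\mathrm d\Omega_0=\psi^+(0)\psi^+(0)^\dagger\dd\mu$ on $B\cap\R$, for a finite scalar measure $\mu$. Now \eqref{eq:transform} gives
\[
\mathrm d\Omega_{p_n}=\psi^+(p_n)\psi^+(p_n)^\dagger\dd\mu\longrightarrow0\qquad\text{near }\lambda_0\,.
\]
Therefore $\lambda_0\notin\sigma(L_{q_\infty})$. \qed

\subsection{Proof of Theorem \ref{thm:main} (ii)}

We first show that, after an entire cutoff, $G_n^+$ is asymptotically equal to the Cauchy transform of its jump.

\begin{lemma}\label{lem:cutoff}
Let $\lambda_0>\lambda_*$. There are bounded open intervals $I\subset I'$ around $\lambda_0$ and entire functions $\chi_n$ with the following properties. On $\R$ we have $0\le\chi_n\le1$, and $\chi_n\to1$ on $I$. The measures $\nu_n=\chi_nT_n\dd\Omega_0|_{I'}$ tend to zero weak-$*$. The functions $H_n=\chi_nG_n^+-\Cau\nu_n$ are holomorphic across $I'$ and tend to zero uniformly on $I$.
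\end{lemma}
\begin{proof}
Choose $\delta>0$ such that $u>0$ off $\R$ in a neighborhood of the rectangle $B=\{|\Real z-\lambda_0|\le2\delta,\ |y|\le\delta\}$. Let $I$ and $I'$ have center $\lambda_0$ and radii $\delta/2$ and $3\delta$. Choose $\eta>0$ such that $u>\eta\delta^2$ on the horizontal sides of $B$. Define
\[
\chi_n(z)=\sqrt{\frac{\eta\tau_n}\pi}\int_Ie^{-\eta\tau_n(z-\lambda)^2}\dd\lambda\,.
\]
These functions have the stated properties on $\R$, and
\[
|\chi_n(z)|\le\exp\big(\eta\tau_n(y^2-\dist(\Real z,I)^2)\big)\,.
\]
By \eqref{eq:Grate}, $\chi_nG_n^+\to0$ uniformly near the horizontal sides of $B$. On the vertical sides $|\chi_n|\le e^{-\eta\delta^2\tau_n}$, so Lemma \ref{lem:sub} gives $\|\chi_nG_n^+\|\le C/|y|$ there. The measures $\nu_n$ are uniformly bounded by \eqref{eq:CS}. Hence $\|H_n\|\le C/|y|$ on $\del B$. By \eqref{eq:max}, $(H_n)$ is a normal family in the interior of $B$.

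Let $(H,\nu)$ be a limit point of $(H_n,\nu_n)$. Then $\nu$ is supported in $\bar I$. We have $H=-\Cau\nu$ near both horizontal sides, and hence in both halves of $B$. So $\Cau\nu$ has no jump near $\bar I$. Thus $\nu=0$, and then $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Let $I,I'$ be as in Lemma \ref{lem:cutoff}. Fix $e\in\C^2$ with $|e_2|^2-|e_1|^2=1$. We claim that
\begin{equation}\label{eq:claim}
e^\dagger\Real F_\infty(\lambda)\,e\ge1\qquad\text{for almost every }\lambda\in I\cap\Sigma^+_\ac\,.
\end{equation}
In this proof $s_\pm$ are the Weyl functions at $p=0$.

\textbf{A pointwise lower bound.} For $\lambda\in\Sigma^+_\ac$ let $\Psi_n=(1-|s_+|^2)^{-1/2}\psi^+(p_n;\lambda)$. By \eqref{eq:sym}, $|\Psi_{n,2}|^2-|\Psi_{n,1}|^2=1$. Hence
\[
|e^\dagger\Psi_n|\ge|e_2||\Psi_{n,2}|-|e_1||\Psi_{n,1}|\ge1\,.
\]
For $f\in\C^2$, formula \eqref{eq:rankone} gives
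\[
G_n^+(\lambda)f=2\kappa_f(\lambda)\Psi_n\,,\qquad\kappa_f=\sqrt{1-|s_+|^2}\;\frac{s_-f_1+f_2}{1-s_+s_-}\,.
\]
Put $m_f=f^\dagger\Real F_0\,f$. At a given $\lambda$, the choice $f=(1-|s_+|^2)^{-1/2}(-s_+,1)^T$ yields $\kappa_f=1$ and $f^\dagger F_0f=2+f^\dagger\sigma_3f=1$. So, for fixed $0<\epsilon<1$, the sets
\[
E_f=\{\lambda\in I\cap\Sigma_\ac^+:|\kappa_f(\lambda)|>1-\epsilon,\ m_f(\lambda)<1+\epsilon\}
\]
cover almost all of $I\cap\Sigma^+_\ac$ as $f$ runs through a countable dense subset of $\C^2$. Fix such an $f$. We have shown that
\begin{equation}\label{eq:lower}
|e^\dagger G_n^+f|\ge2(1-\epsilon)\qquad\text{on }E_f\,.
\end{equation}

\textbf{Localization.} Let $\mu=f^\dagger\Omega_0f|_{I'}$, $\mu_n=e^\dagger\Omega_{p_n}e$ and $\mu_\infty=e^\dagger\Omega_\infty e$. By \eqref{eq:CS}, $e^\dagger\nu_nf=\phi_n\mu$ with $|\phi_n|^2\mu\le\mu_n$. So $(\phi_n)$ is bounded in $L^2(\mu)$. Since $\nu_n\to0$ weak-$*$, it converges weakly to zero in $L^2(\mu)$.

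Let $A\subset E_f$ be compact, and null for the singular parts of $\mu$ and $\mu_\infty$. For compact $K\subset I'\setminus A$, weak convergence gives $\Cau(\phi_n\mu|_K)\to0$ pointwise on $A$. The mass of $\phi_n\mu$ on $I'\setminus(A\cup K)$ is at most $C\mu(I'\setminus(A\cup K))^{1/2}$. By the choice of $K$ this can be made arbitrarily small, uniformly in $n$. Kolmogorov's inequality now shows that $\Cau(\phi_n\mu|_{I'\setminus A})\to0$ in measure on $A$. With Lemma \ref{lem:cutoff} we obtain
\[
\chi_ne^\dagger G_n^+f-\Cau(\phi_n\mu|_A)\longrightarrow0\qquad\text{in measure on }A\,.
\]

\textbf{Plancherel's inequality.} On $A$ we have $\mu=m_f\dd\lambda$. By \eqref{eq:lower}, Fatou's lemma and \eqref{eq:cauchy},
\begin{align*}
4(1-\epsilon)^2|A|&\le\liminf_n\|\Cau(\phi_n\mu|_A)\|_{L^2}^2\le4\liminf_n\int_A|\phi_n|^2m_f^2\dd\lambda\\
&\le4(1+\epsilon)\limsup_n\mu_n(A)\le4(1+\epsilon)\mu_\infty(A)\,.
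\end{align*}
The last step uses vague convergence and the compactness of $A$. By inner regularity, the density of $\mu_\infty$ is at least $(1-\epsilon)^2/(1+\epsilon)$ almost everywhere on $E_f$. We vary $f$ and let $\epsilon\to0$. This proves \eqref{eq:claim}.

\textbf{Conclusion.} For almost every $\lambda\in I\cap\Sigma_\ac^+$, the bound \eqref{eq:claim} holds for a dense set of admissible $e$, and hence for all of them. The nonnegative matrix $\Real F_\infty(\lambda)$ has equal diagonal entries $\alpha$ and off-diagonal entries $\beta,\bar\beta$. By \eqref{eq:det},
\[
1\le\inf_ee^\dagger\Real F_\infty\,e=\inf_{\theta\ge0}\big(\alpha\cosh\theta-|\beta|\sinh\theta\big)=\sqrt{\alpha^2-|\beta|^2}=\sqrt{1-r_{q_\infty}^2}\,.
\]
So $r_{q_\infty}(\lambda)=0$. Countably many intervals $I$ cover $(\lambda_*,\infty)$.
\end{proof}

\section{Proof of Theorems \ref{thm:riemann} and \ref{thm:periodic}}

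Put $\Sigma_\pm=\R\setminus(a_\pm,b_\pm)$ in case (R), and $\Sigma_\pm=\sigma(L_{q_\pm})$ in case (P). In both cases $\Sigma_\pm$ is a locally finite union of nondegenerate closed intervals, unbounded in both directions. The asymptotic analysis uses only the following properties of the data.

\begin{lemma}\label{lem:data}
Under (R) or (P), we have $\Sigma^\pm_\ess=\Sigma_\pm$, the set $\Sigma_\pm\setminus\Sigma_\ac^\pm$ has measure zero, and $r_{q_0}\in L^1(\R)$.
\end{lemma}
\begin{proof}
See Appendix A.
\end{proof}

\subsection{Uniform bounds}

The next lemma comes from a trace formula of the type studied in \cite{GS,CG}.

\begin{lemma}\label{lem:bound}
Let $q:\R\to\C$ be bounded and continuous with $r_q\in L^1$. Then $|q|\le\frac12\|r_q\|_{L^1}$, and $q$ has a modulus of continuity that depends only on $r_q$.
\end{lemma}
\begin{proof}
Fix $x,\theta\in\R$, and let $\alpha=e^{-i\theta}s_+(x;\cdot)$ and $\beta=e^{i\theta}s_-(x;\cdot)$. Define
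\begin{equation}\label{eq:gamma}
\gamma=F_{11}+\tfrac12\big(e^{-i\theta}F_{12}+e^{i\theta}F_{21}\big)=\frac{(1+\alpha)(1+\beta)}{1-\alpha\beta}\,.
\end{equation}
Then $\frac2\gamma=\frac{1-\alpha}{1+\alpha}+\frac{1-\beta}{1+\beta}$, so $\Real\gamma>0$ on $\C^+$. On the real line
\[
\Big|\Imag\frac1\gamma\Big|\le\frac12\Big|\frac{1-\alpha}{1+\alpha}-\frac{1-\bar\beta}{1+\bar\beta}\Big|=\frac{r_q}{|\gamma|}\,,
\]
and so $|\arg\gamma|\le\frac\pi2r_q$. Since $\gamma(iy)\to1$ as $y\to\infty$, we obtain
\begin{equation}\label{eq:exp}
\log\gamma(z)=\frac1\pi\int\frac{\arg\gamma(\lambda)}{\lambda-z}\dd\lambda\,.
\end{equation}
By \eqref{eq:duhamel}, $2ys_+(x;iy)\to-q(x)$ and $2ys_-(x;iy)\to\overline{q(x)}$. Therefore
\[
\Imag\big(e^{-i\theta}q(x)\big)=\lim_{y\to\infty}iy\log\gamma(iy)=-\frac1\pi\int\arg\gamma\dd\lambda\,.
\]
This gives the bound on $|q|$. At finite $y$, the error in the limit is at most $\frac12\int r_q\frac{|\lambda|}{|\lambda-iy|}\dd\lambda$, uniformly in $x$. For fixed $y$, the function $\log\gamma(iy)$ is Lipschitz in $x$ by \eqref{eq:riccati}, with a constant depending only on $y$ and $\|r_q\|_{L^1}$. This gives the modulus of continuity.
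\end{proof}

By \eqref{eq:rcons} and Lemma \ref{lem:data}, every solution with data (R) or (P) satisfies
\begin{equation}\label{eq:apriori}
|q(t,x)|\le\tfrac12\|r_{q_0}\|_{L^1}
\end{equation}
and is uniformly equicontinuous in $x$. In Appendix B we deduce that a global solution exists. By the Arzel\`a-Ascoli theorem, every sequence of translates has locally uniform limit points, and Theorem \ref{thm:main} applies to them.

\subsection{The threshold is determined by the velocity}

Let $S(\lambda)$ be the closure of $\Sigma_\ess(\lambda)$. In case (R) this is the set $S$ used in \eqref{eq:V}. We call a locally bounded function $w$ with $w(\bar z)=w(z)$ \emph{adapted to $S(\lambda)$} if it is harmonic off $S(\lambda)$ and tends to zero at all points of $S(\lambda)$ outside a discrete set. We need two facts.

\begin{lemma}\label{lem:potential}
\begin{enumerate}[(i)]
\item A subharmonic function $w\ge0$ on $\C$ with $w\le C(1+|z|)/(1+|y|)$ is constant.
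\item If $w_1,w_2$ are adapted to $S(\lambda)$ and $w_2>0$ on $\C^+$, then $w_1/w_2$ has a limit as $z\to\lambda$ in $\C^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(i)$ The function is bounded on the two diagonals. By the Phragm\'en-Lindel\"of principle it is bounded in the four sectors between them. Liouville's theorem applies.

$(ii)$ If $\lambda\notin S(\lambda)$, both functions are harmonic near $\lambda$, and $w_2(\lambda)>0$. If $\lambda$ is an interior point of $S(\lambda)$, both extend harmonically from $\C^+$ by odd reflection. Then $w_1/y$ and $w_2/y$ are continuous at $\lambda$, and the second is positive by Hopf's lemma. If $\lambda$ is an endpoint, a square root maps the slit disc onto a half-disc, and the same argument applies.
\end{proof}

\begin{lemma}\label{lem:Lambda}
For $c\in\R$, the exponent $u=u_c$ and its threshold $\lambda_*=\Lambda(c)$ depend only on $c$ and $\Sigma_\pm$. The function $u_c$ is adapted to $S(\Lambda(c))$, and $\Lambda$ is a decreasing homeomorphism of $\R$. In case (R), $V(\Lambda(c))=c$.
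\end{lemma}
\begin{proof}
\textbf{Boundary conditions.} By \eqref{eq:gapharm} and its counterpart below $\lambda_*$, the function $u$ is harmonic off $S(\lambda_*)$. Here $\lambda_*$ is removable if it lies in a gap. For almost every $\lambda\in\Sigma_+$ we have
\[
|\psi_2^+(p_n;\lambda)|^2\ge|\psi_2^+(p_n;\lambda)|^2-|\psi_1^+(p_n;\lambda)|^2=1-|s_+(0;\lambda)|^2>0\,.
\]
So the boundary values satisfy $\limsup u_n(\lambda)\le0$. Consider a half-disc with diameter in $\Sigma_+$. The functions $u_n$ are uniformly bounded there. By Fatou's lemma, $u$ is at most a constant times the harmonic measure of the semicircle. Since $u>0$ near $(\lambda_*,\infty)$, it follows that $u$ tends to zero at the interior points of $\Sigma_+\cap(\lambda_*,\infty)$. The argument for $\Sigma_-$ is symmetric. Thus $u$ is adapted to $S(\lambda_*)$.

\textbf{Uniqueness.} Let $u,\tilde u$ be exponents with the same $c$ and $\Sigma_\pm$, and with thresholds $\lambda_*\le\tilde\lambda_*$. The function $w=|u-\tilde u|$ is subharmonic off $\R$. Near a point of $(\lambda_*,\tilde\lambda_*)$ it equals $u^++\tilde u^-$, which is subharmonic by Lemma \ref{lem:sub}. Near any other real point outside a discrete set, either $u$ and $\tilde u$ are both harmonic, or $w$ is continuous and vanishes on $\R$. In both cases $w$ is subharmonic there. So $w$ is subharmonic in $\C$. By \eqref{eq:asym} and Lemma \ref{lem:potential} $(i)$ it is constant. It vanishes on far intervals of $\Sigma_+$, so $u=\tilde u$. Hence $\lambda_*=\tilde\lambda_*$.

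\textbf{Monotonicity.} Let $c<c'$, and compute the exponents along $(n,cn)$ and $(n,c'n)$. For fixed $z\in\C^+$, the quantity $N=|\psi^+_2|^2-|\psi_1^+|^2$ is comparable to $|\psi_2^+|^2$, uniformly in $p$. By \eqref{eq:form}, $\del_xN\le-2yN$. Also $|\del_x\log|\psi^+_2||\le y+M$. Hence
\begin{equation}\label{eq:mono}
(c'-c)\,y\le u_{c'}-u_c\le(c'-c)(y+M)\qquad\text{on }\C^+.
\end{equation}
In particular $\Lambda(c')\le\Lambda(c)$. Suppose that both equal $\lambda$. By Lemma \ref{lem:potential} $(ii)$, the quotients $u_c/(u_{c'}-u_c)$ and $u_{c'}/(u_{c'}-u_c)$ have limits at $\lambda$. Each takes both signs in every neighborhood of $\lambda$, by Lemma \ref{lem:sign}. So both limits vanish. This is impossible, because the quotients differ by one.

\textbf{Continuity.} Suppose that $\Lambda$ jumps over an open interval $I$ at $c_0$. For $c>c_0$, both the measure $\Delta u_c$ and the boundary values of $u_c$ are nonnegative on $I$. For $c<c_0$ both are nonpositive. By \eqref{eq:mono}, $u_{c_0}$ is harmonic across $I$ and vanishes on $I$. Being even in $y$, it vanishes identically. This contradicts \eqref{eq:asym}. So $\Lambda$ is continuous, and it is onto because $|c+4\Lambda(c)|\le C$.

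\textbf{The formula.} In case (R), let $k,\omega$ belong to $S(\lambda_*)$. The even extensions of $\Imag k$ and $\Imag\omega$ are adapted to $S(\lambda_*)$, since $k'$ and $\omega'$ are imaginary in the gaps. On $\C^+$ we have $\Imag k=y+O(1)$, so $\Imag k>0$ by the minimum principle. Also $\Imag\omega=\Imag(2z^2)+O(1)$. Lemma \ref{lem:potential} $(i)$, applied to $|u_c-c\Imag k-\Imag\omega|$, gives $u_c=c\Imag k+\Imag\omega$. By Lemma \ref{lem:potential} $(ii)$, the limit \eqref{eq:V} exists and $u_c/\Imag k\to c-V(\lambda_*)$ at $\lambda_*$. Since $u_c$ takes both signs near $\lambda_*$, this limit is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Set $\Lambda(\pm\infty)=\mp\infty$. By Theorem \ref{thm:main} and Lemmas \ref{lem:data} and \ref{lem:Lambda}, each limit point is reflectionless on $\Sigma_\ess(\Lambda(c))$, and its spectrum lies in $\Sigma_\ess(\Lambda(c))\cup\{\Lambda(c)\}$. By \eqref{eq:det}, its spectral density is nonzero almost everywhere on $\Sigma_\ess(\Lambda(c))$. So this set lies in the spectrum.
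\end{proof}

\subsection{Reflectionless potentials with two gaps}

The following computation is classical. We include it to cover the degenerate cases.

\begin{lemma}\label{lem:twogap}
Let $\lambda_1\le\lambda_2\le\lambda_3\le\lambda_4$ and $\Gamma=(\lambda_1,\lambda_2)\cup(\lambda_3,\lambda_4)$. Let $q$ be bounded, continuous and reflectionless on $\R\setminus\Gamma$, with $\sigma(L_q)\cap\Gamma=\emptyset$. Then $q$ is smooth and satisfies \eqref{eq:cnoidal}, with the conventions of Theorem \ref{thm:riemann}.
\end{lemma}
\begin{proof}
Multiplication of $q$ by $e^{i\alpha x}$ shifts all spectral data by $-\alpha/2$ and adds $\alpha|q|^2$ to the current $J=\Imag(\bar q\del_xq)$. So we may assume $\sum\lambda_j=0$. Then
\[
R(z)=\prod_j(z-\lambda_j)=\big((z+\tfrac d2)^2-g_1^2\big)\big((z-\tfrac d2)^2-g_2^2\big)\,.
\]
Let $\gamma$ be as in \eqref{eq:gamma}. Off $\Gamma$ we have $\arg\gamma=0$. On each interval of $\Gamma$ the function $i\gamma$ is real and increasing. So $\arg\gamma$ equals $\frac\pi2$ to the left of some point $\mu_j$ of the closed interval, and $-\frac\pi2$ to the right of it. By \eqref{eq:exp},
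\[
\gamma=(z-\mu_1)(z-\mu_2)/\sqrt R\,.
\]
As this holds for every $\theta$, we obtain
\[
\sqrt R\,F=\begin{pmatrix}f&-ih\\i\bar h&f\end{pmatrix}.
\]
Here $f$ is a monic real quadratic polynomial in $z$, $h$ has degree at most one, and $\bar h$ has the conjugate coefficients. From $\det F=1$ and $\del_xF=UF+F(iz\sigma_3+Q)$ we get
\[
f^2-h\bar h=R\,,\qquad\del_xh=-2izh+2iqf\,.
\]
Comparing coefficients, we find $f=z^2+f_0$, $h=qz+\frac i2\del_xq$ and $\del_{xx}q=4f_0q$. With $\rho=|q|^2$ we also find
\begin{gather*}
2f_0=\rho-\tfrac12d^2-g_1^2-g_2^2\,,\qquad J=d(g_1^2-g_2^2)\,,\\
\tfrac14|\del_xq|^2=f_0^2-\big(\tfrac14d^2-g_1^2\big)\big(\tfrac14d^2-g_2^2\big)\,.
\end{gather*}
So $q$ is smooth, and the formula for the current holds. Let $\mathcal P(\rho)=\prod_{j=1}^3(\rho-\rho_j)$. Substitution gives
\[
(\del_x\rho)^2=4\big(\rho|\del_xq|^2-J^2\big)=4\mathcal P(\rho)\,,\qquad\del_{xx}\rho=2|\del_xq|^2+8f_0\rho=2\mathcal P'(\rho)\,.
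\]
We have $\rho_1\le\rho_2\le\rho_3$, and $\rho\le\rho_2$ by Lemma \ref{lem:bound}. The solutions of these two equations with $\rho\le\rho_2$ are those listed in \eqref{eq:cnoidal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riemann}]
By Lemma \ref{lem:Lambda}, $V=\Lambda^{-1}$ is a decreasing homeomorphism. Let $c\in\R$ and $\lambda=V^{-1}(c)$. The complement of $\Sigma_\ess(\lambda)\cup\{\lambda\}$ is the set $\Gamma$ given by \eqref{eq:lambdas}. By Theorem \ref{thm:main} and Lemma \ref{lem:data}, the limit $q_\infty$ satisfies the hypotheses of Lemma \ref{lem:twogap}. This proves \eqref{eq:cnoidal}.

If $\lambda\in(a_-,b_-)\cap(a_+,b_+)$ is not an eigenvalue, then $\lambda\notin\sigma(L_{q_0})$, and so $\lambda\notin\sigma(L_{q_\infty})$. Lemma \ref{lem:twogap} then applies with the single gap $(a_-,b_+)$ and gives $|q_\infty|^2=\rho_2$. For $c=\pm\infty$ it applies with the single gap $(a_\pm,b_\pm)$ and gives the end states.
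\end{proof}

\appendix

\section{Spectral properties of the initial data}

We prove Lemma \ref{lem:data}. Statements about one half-line are proved for $\R_+$; the case of $\R_-$ is symmetric.

\textbf{The essential spectrum.} Multiplication by an $L^2$ function is relatively compact with respect to a Dirac operator with bounded coefficients. This settles case (P), and case (R) with $\rho_+=0$. If $\rho_+>0$, then $q_0=|q_0|e^{i\phi}$ for large $x$, where $|q_0|-\sqrt{\rho_+}$ and $\del_x\phi-v_+$ lie in $L^2$. Conjugation by $e^{i\phi\sigma_3/2}$ turns $L_{q_0}$ into an $L^2$ perturbation of $L_{\sqrt{\rho_+}}-v_+/2$. The latter operator has spectrum $\Sigma_+$.

\textbf{A stability estimate.} For real $z=\lambda$, the flow of the first equation in \eqref{eq:riccati} consists of isometries of the hyperbolic metric $|\mathrm ds|/(1-|s|^2)$ on the disc. Let $s$ be a solution in the disc, and let $\tilde s$ be a function in the disc that solves the equation up to an error $\mathcal R$. Then the hyperbolic distance satisfies
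\begin{equation}\label{eq:stab}
|\del_x\dist(s,\tilde s)|\le\frac{|\mathcal R|}{1-|\tilde s|^2}\,.
\end{equation}

\textbf{Periodic potentials.} Let $s^0(x;\lambda)$ be the function $s_+$ of the periodic potential $q_+$. It is periodic in $x$. By Floquet theory, $|s^0|<1$ for almost every $\lambda\in\Sigma_+$. We claim that, outside a set of $\lambda$ of finite measure,
\begin{equation}\label{eq:wkb}
s^0(x;\lambda)=\frac{q_+(x)}{2i\lambda}+O(\lambda^{-2})\qquad\text{uniformly in }x\,.
\end{equation}
Solving \eqref{eq:riccati} in powers of $1/\lambda$, we find a periodic function $\tilde s=\sum_{j=1}^4c_j(x)\lambda^{-j}$ with $c_1=q_+/(2i)$ and $\mathcal R=O(\lambda^{-4})$. The substitution
\[
\psi=(1-|\tilde s|^2)^{-1/2}\begin{pmatrix}1&\tilde s\\\overline{\tilde s}&1\end{pmatrix}\tilde\psi
\]
makes the off-diagonal entries of $U$ of size $O(\lambda^{-4})$. The diagonal part becomes $-i\sigma_3$ times the sum of $\lambda$ and a real convergent power series in $1/\lambda$. So the monodromy acts on the closed disc as $w\mapsto e^{-2i\vartheta(\lambda)}w+O(\lambda^{-4})$, where $\vartheta'$ tends to the period as $|\lambda|\to\infty$.

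The set where $|\sin\vartheta|<\lambda^{-2}$ has finite measure. Outside it, and for large $|\lambda|$, Rouch\'e's theorem shows that the monodromy has exactly one fixed point in the closed disc, and that this point is $O(\lambda^{-2})$. It corresponds to $s^0(0;\lambda)$. Now \eqref{eq:stab}, used over one period, proves \eqref{eq:wkb}.

\textbf{Case (P).} Let $f=q_0-q_+$ on $\R_+$. Assume first that $f$ vanishes for large $x$, so that $s_+=s^0$ there. With $\tilde s=s^0$ we have $|\mathcal R|\le2|f|$. So \eqref{eq:stab} gives
\begin{equation}\label{eq:disc1}
\dist\big(s_+(\lambda),s^0(0;\lambda)\big)\le C(\lambda)\|f\|_{L^1}\qquad\text{for almost every }\lambda\in\Sigma_+\,.
\end{equation}
Next let $|\lambda|$ be large and such that \eqref{eq:wkb} holds. For $\tilde s=s^0+\frac f{2i\lambda}+\frac{f'}{4\lambda^2}$ the error is
\[
\mathcal R=\frac{f''}{4\lambda^2}+\overline{q_0}\,\tilde s^2-\overline{q_+}\,(s^0)^2=O(\lambda^{-2})\big(|f|+|f'|+|f''|\big)\,.
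\]
Hence
\begin{equation}\label{eq:disc2}
\Big|s_+(\lambda)-\frac{q_0(0)}{2i\lambda}\Big|\le C\lambda^{-2}\,,
\end{equation}
where $C$ depends only on $q_+$ and on a bound for $\|f\|_{W^{2,1}}$. Both \eqref{eq:disc1} and \eqref{eq:disc2} confine $s_+(\lambda)$ to closed convex sets, so they are preserved under weak-$*$ limits. By truncation and Lemma \ref{lem:weak}, they hold for every $f\in W^{2,1}(\R_+)$.

Now \eqref{eq:disc1} shows that $|s_+|<1$ almost everywhere on $\Sigma_+$. The function $\overline{s_-}$ solves the same Riccati equation as $s_+$, so it also satisfies \eqref{eq:disc2}. Thus $r_{q_0}=O(\lambda^{-2})$ outside a set of finite measure. Since $r_{q_0}\le1$, we conclude that $r_{q_0}\in L^1$.

\textbf{Case (R).} We follow the method of P. Deift and R. Killip \cite{DK}. Let $\varrho\ge0$. Let $w$ be smooth, and constant of modulus $\sqrt\varrho$ near each of $\pm\infty$. The classical trace formula for the energy \cite[Part I]{FT} states that
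\begin{equation}\label{eq:trace}
\int_{\lambda^2>\varrho}|\lambda|\sqrt{\lambda^2-\varrho}\,\log\frac1{1-r_w^2}\dd\lambda\le\frac\pi4\int_\R|\del_xw|^2+(|w|^2-\varrho)^2\dd x\,,
\end{equation}
the difference being a nonnegative sum over the eigenvalues.

The left-hand side is lower semicontinuous under weak-$*$ convergence of $w$. Indeed, by \eqref{eq:det} the logarithm equals
\[
2\log|1-s_+s_-|-\log(1-|s_+|^2)-\log(1-|s_-|^2)\,.
\]
The holomorphic functions $\log(1-s_+s_-)$ have bounded imaginary part, so their boundary values are bounded in $L^2(\mathrm d\lambda/(1+\lambda^2))$. By Lemma \ref{lem:weak} they converge weakly. The other two terms are convex in $s_\pm$. This gives lower semicontinuity on bounded intervals, and hence on the whole domain.

Now let $\del_xw$ and $|w|-\sqrt\varrho$ lie in $L^2(\R)$. By truncation and mollification, $w$ is a weak-$*$ limit of potentials as above with bounded energy. So the left-hand side of \eqref{eq:trace} is finite. Therefore $r_w<1$ for almost every $\lambda$ with $\lambda^2>\varrho$, and $\lambda r_w\in L^2$. In particular $r_w\in L^1$.

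Choose a smooth function $q^0$ with $q^0(0)=q_0(0)$ that equals $\sqrt{\rho_\pm}e^{iv_\pm x}$ for $\mp x\ge1$. Let $q^\pm$ equal $q_0$ on $\R_\pm$ and $q^0$ on $\R_\mp$. The preceding paragraph applies to $w=e^{-iv_\pm x}q^\pm$. It shows that $r_{q^\pm}\in L^1$ and, by \eqref{eq:det}, that the Weyl function $s_\pm$ of $q_0$ has modulus less than one almost everywhere on $\Sigma_\pm$. Also $r_{q^0}\in L^1$ by case (P). Finally, \eqref{eq:r} is the pseudohyperbolic distance between $s_+$ and $\overline{s_-}$. The triangle inequality gives
\[
r_{q_0}\le r_{q^+}+r_{q^0}+r_{q^-}
\]
for almost every large $|\lambda|$. Hence $r_{q_0}\in L^1$. \qed

\section{Existence of the transfer matrix and of global solutions}

\begin{proof}[Proof of Lemma \ref{lem:T}]
Let $q^\epsilon$ be a space-time mollification of $q$, with matrices $U^\epsilon,W^\epsilon$. A computation shows that $\mathcal R^\epsilon=\del_tU^\epsilon-\del_xW^\epsilon+[U^\epsilon,W^\epsilon]$ is off-diagonal. Its entries are
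\[
\del_tq^\epsilon-i\del_{xx}q^\epsilon+2i(|q^\epsilon|^2-1)q^\epsilon=2i\big(|q^\epsilon|^2q^\epsilon-(|q|^2q)^\epsilon\big)
\]
and the conjugate. Since $q$ is continuous, $\mathcal R^\epsilon\to0$ locally uniformly. By Fubini's theorem there are a point $x_1$ and a sequence $\epsilon\to0$ along which $\del_xq^\epsilon(\cdot,x_1)$ converges in $L^2_\loc$.

Define $T^\epsilon$ by $T^\epsilon(0,x_1)=1$, by solving $\del_tT^\epsilon=W^\epsilon T^\epsilon$ on the line $x=x_1$, and then by solving $\del_xT^\epsilon=U^\epsilon T^\epsilon$. These matrices converge locally uniformly in $(t,x,z)$, and
\[
\del_tT^\epsilon-W^\epsilon T^\epsilon=T^\epsilon\int_{x_1}^x(T^\epsilon)^{-1}\mathcal R^\epsilon T^\epsilon\dd x'\longrightarrow0\,.
\]
So the limit solves both equations. We normalize it at $p=0$ by multiplication from the right. Both $X=U$ and $X=W$ are traceless and satisfy $X(z)\sigma_3+\sigma_3X(\bar z)^\dagger=0$ and $X(\bar z)=\sigma_1\overline{X(z)}\sigma_1$. This gives \eqref{eq:sym}.

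At equal times, \eqref{eq:growth} is Gr\"onwall's inequality. For different times let $\psi=Tf$ with $f\in\C^2$, and let $\varphi\ge0$ be a fixed bump function translated to an arbitrary point $x$. Then $N(t)=\int\varphi|\psi|^2$ is comparable to $|\psi(t,x')|^2$ for every $x'$ in the support of $\varphi$. In $N'=2\Real\int\varphi\,\psi^\dagger W\psi$ we integrate the term containing $\del_xQ$ by parts and use $\del_x\psi=U\psi$. This gives $|N'|\le CN$, and \eqref{eq:growth} follows.
\end{proof}

\begin{proof}[Existence of a global solution under (R) or (P)]
In case (P), let $\mathbf q_\pm$ be the global smooth periodic solutions with data $q_\pm$. In case (R), let $w_\pm$ be a mollification of the function $e^{-iv_\pm x}q^\pm$ from Appendix A, and set
\[
\mathbf q_\pm(t,x)=e^{iv_\pm x-i(v_\pm^2+2\rho_\pm-2)t}\,w_\pm(x-2v_\pm t)\,.
\]
This solves (GP) up to a modulated translate of $w_\pm''-2(|w_\pm|^2-\rho_\pm)w_\pm\in H^1$.

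In both cases, join $\mathbf q_-$ to $\mathbf q_+$ by a smooth partition of unity in $x$. The result $\mathbf q\in C(\R;W^{1,\infty})$ solves (GP) up to an error in $C(\R;H^1)$, and $q_0-\mathbf q(0)\in H^1$. Since $H^1$ is an algebra, the contraction principle gives a maximal solution $q=\mathbf q+f$ with $f$ continuous in $H^1$. On bounded time intervals, the $H^1$ norm of the source term in the equation for $f$ is at most $C(\|f\|_{L^\infty})(1+\|f\|_{H^1})$. By \eqref{eq:apriori}, $\|f\|_{L^\infty}$ stays bounded there. Gr\"onwall's inequality shows that the solution is global.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis and M. Fagotti. Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents. \emph{Phys. Rev. Lett.} 117 (2016), 207201.
\bibitem{BGS} F. B\'ethuel, P. Gravejat and D. Smets. Asymptotic stability in the energy space for dark solitons of the Gross-Pitaevskii equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 1327--1381.
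\bibitem{Bikbaev} R.F. Bikbaev. Finite-gap attractors and transition processes of the shock-wave type in integrable systems. \emph{J. Math. Sci.} 77 (1995).
\bibitem{deBranges} L. de Branges. \emph{Hilbert spaces of entire functions}. Prentice-Hall, 1968.
\bibitem{BP} S.V. Breimesser and D.B. Pearson. Asymptotic value distribution for solutions of the Schr\"odinger equation. \emph{Math. Phys. Anal. Geom.} 3 (2000), 385--403.
\bibitem{CDY} O.A. Castro-Alvaredo, B. Doyon and T. Yoshimura. Emergent hydrodynamics in integrable quantum systems out of equilibrium. \emph{Phys. Rev. X} 6 (2016), 041065.
\bibitem{CG} S. Clark and F. Gesztesy. Weyl-Titchmarsh $M$-function asymptotics, local uniqueness results, trace formulas, and Borg-type theorems for Dirac operators. \emph{Trans. Amer. Math. Soc.} 354 (2002), 3475--3534.
\bibitem{CJ} S. Cuccagna and R. Jenkins. On the asymptotic stability of $N$-soliton solutions of the defocusing nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 343 (2016), 921--969.
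\bibitem{DK} P. Deift and R. Killip. On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials. \emph{Comm. Math. Phys.} 203 (1999), 341--347.
\bibitem{EGGK} G.A. El, V.V. Geogjaev, A.V. Gurevich and A.L. Krylov. Decay of an initial discontinuity in the defocusing NLS hydrodynamics. \emph{Physica D} 87 (1995), 186--192.
\bibitem{EH} G.A. El and M.A. Hoefer. Dispersive shock waves and modulation theory. \emph{Physica D} 333 (2016), 11--65.
\bibitem{FT} L.D. Faddeev and L.A. Takhtajan. \emph{Hamiltonian methods in the theory of solitons}. Springer, 1987.
\bibitem{FLYZ} E. Fan, G. Li, Y. Yang and L. Zhang. Painlev\'e XXXIV asymptotics for the defocusing nonlinear Schr\"odinger equation with a finite-genus algebro-geometric background. arXiv:2602.13589.
\bibitem{FLQ} S. Fromm, J. Lenells and R. Quirchmayr. The defocusing nonlinear Schr\"odinger equation with step-like oscillatory initial data. arXiv:2104.03714.
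\bibitem{GS} F. Gesztesy and B. Simon. The xi function. \emph{Acta Math.} 176 (1996), 49--71.
\bibitem{GK} A.V. Gurevich and A.L. Krylov. Dissipationless shock waves in media with positive dispersion. \emph{Sov. Phys. JETP} 65 (1987), 944--953.
\bibitem{GP} A.V. Gurevich and L.P. Pitaevskii. Nonstationary structure of a collisionless shock wave. \emph{Sov. Phys. JETP} 38 (1974), 291--297.
\bibitem{Jenkins} R. Jenkins. Regularization of a sharp shock by the defocusing nonlinear Schr\"odinger equation. \emph{Nonlinearity} 28 (2015), 2131--2180.
\bibitem{Klaus} F. Klaus. Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$. arXiv:2609.29147.
\bibitem{KL} H. Koch and X. Liao. Conserved energies for the one dimensional Gross-Pitaevskii equation. \emph{Adv. Math.} 377 (2021), 107467.
\bibitem{Koosis} P. Koosis. \emph{Introduction to $H_p$ spaces}, 2nd ed. Cambridge University Press, 1998.
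\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu and S. Zhang. Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions. arXiv:2609.23324.
\bibitem{Remling} C. Remling. The absolutely continuous spectrum of Jacobi matrices. \emph{Ann. of Math.} 174 (2011), 125--171.
\bibitem{Remling2} C. Remling. Generalized reflection coefficients. \emph{Comm. Math. Phys.} 337 (2015), 1011--1026.
\bibitem{WY} D.-S. Wang and P. Yan. Rigorous asymptotic analysis for the Riemann problem of the defocusing nonlinear Schr\"odinger hydrodynamics. arXiv preprint, 2023.
\bibitem{WF} Z. Wang and E. Fan. The defocusing NLS equation with nonzero background: large-time asymptotics in the solitonless region. arXiv:2108.09677.
\bibitem{Wegner} R. Wegner. Global-in-time well-posedness of the one-dimensional hydrodynamic Gross-Pitaevskii equations without vacuum. \emph{Z. Angew. Math. Phys.} 74 (2023). doi:10.1007/s00033-023-02089-4.
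\bibitem{Weidmann} J. Weidmann. \emph{Spectral theory of ordinary differential operators}. Lecture Notes in Math. 1258, Springer, 1987.
\bibitem{ZS} V.E. Zakharov and A.B. Shabat. Interaction between solitons in a stable medium. \emph{Sov. Phys. JETP} 37 (1973), 823--828.
\end{thebibliography}

\end{document}
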